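# Subpolynomial approximation of poset dimension and boxicity in every fixed dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $d$ and $\varepsilon>0$. Given an $n$-element poset of dimension at most $d$, we construct a realizer of size $2^{O((\log n)^\varepsilon)}$ in randomized polynomial time. Given a graph of boxicity at most $d$, we construct a box representation with the same bound on its dimension. No geometric information is supplied with the input. The earlier bound of Adiga, Babu and Chandran was $n^{1-o(1)}$, even for 3-dimensional posets and for rectangle intersection graphs.

## 1. Introduction

The *dimension* of a poset is the least number of linear orders whose intersection is the poset. Any family of linear orders with this intersection is a *realizer*. The *boxicity* of a graph is the least $d$ for which it is the intersection graph of axis-parallel boxes in $\mathbb R^d$. The *Ferrers dimension* of a binary relation $R$ is the least $d$ for which there are maps $x,y$ into $\mathbb R^d$ with $aRa'\iff x(a)\le y(a')$. Points are compared coordinatewise throughout.

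It is NP-hard to recognize posets of dimension 3 [17] and graphs of boxicity 2 [13]. The basic algorithmic question is therefore: *if a low-dimensional representation exists, how good a representation can be found efficiently?*

**Previous results.** Spinrad [14] asked whether even $o(n)$ dimensions can be achieved for graphs of boxicity 2. Felsner, Mustaţă and Pergel [9] asked for an $o(n)$-approximation of poset dimension. Adiga, Babu and Chandran [1] answered both questions with approximation ratio $O(n\sqrt{\log\log n/\log n})$. This is the best bound I know of in the literature, even for boxicity 2 or dimension 3.

When the dimension is unrestricted, Chalermsook, Laekhanukit and Nanongkai [6] rule out ratio $n^{1-\varepsilon}$ unless NP = ZPP. For posets given with a planar diagram, Blake, Hodor, Micek, Seweryn and Trotter [3] recently obtained a constant ratio.

**New results.** In every fixed dimension, $n^{o(1)}$ is achievable.

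**Theorem 1.** *Fix $d\ge1$ and $\varepsilon>0$. There are randomized polynomial-time algorithms that, with probability at least $1/2$, construct the following representations of an $n$-element input, each of dimension $2^{O((\log n)^\varepsilon)}$:*

1. *a realizer of a poset of dimension at most $d$;*
2. *a box representation, and a unit-cube representation, of a graph of boxicity at most $d$;*
3. *a Ferrers representation of a relation of Ferrers dimension at most $d$.*

The representations are exact and can be checked, so the algorithms can be made Las Vegas.

Call a loopless digraph a *$d$-dominance digraph* if there are points $x(v),y(v)\in\mathbb R^d$ such that
$$p\to q\iff x(p)\le y(q).$$
A vertex set is *transitive* if $p\to q\to u$ implies $p\to u$ within that set. Since there are no loops, a transitive set induces a strict partial order.

**Theorem 2.** *Fix $d$ and $\varepsilon>0$. There is a randomized polynomial-time algorithm that, given an $N$-vertex $d$-dominance digraph without the points, partitions it into $2^{O((\log N)^\varepsilon)}$ transitive sets with probability at least $1/2$.*

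Such a digraph has a partition into $d$ acyclic sets, obtained by choosing for each $v$ a coordinate with $x_i(v)>y_i(v)$. The general algorithm of Chalermsook, Gahlawat, Klingelhoefer, Newman and Tang [5] therefore finds $dN^{1-1/d}$ acyclic sets. Theorem 2 replaces this polynomial by $N^{o(1)}$ for dominance digraphs.

Classical approximation algorithms for box graphs, such as [2], take the boxes as input. Theorem 2 gives algorithms that do not need them.

**Corollary 3.** *On graphs of boxicity at most $d$, given without a representation, minimum colouring and maximum-weight independent set can be approximated within $2^{O((\log n)^\varepsilon)}$ in randomized polynomial time.*

**Method.** The algorithm covers the arcs by bicliques, subdivides the bicliques by sampling, solves a semidefinite program, and rounds the solution with a Gaussian vector. The main work is to show that the program has a solution with short vectors.

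If the points were known, one could classify vertices by dyadic scale, as in work on semilinear graphs [15]. There are polylogarithmically many classes. Encoding the class in the vectors is too expensive, because the rounding loss is exponential in the squared length of the vectors. We show by Ramsey arguments that, after the subdivision, much simpler information about each vertex suffices.

The standard ingredients are dyadic biclique covers (see [4]), sampling in the style of $\varepsilon$-nets [11], and Gaussian rounding in the style of Karger, Motwani and Sudan [12].

## 2. Deduction of Theorem 1 and Corollary 3

We use the alternating-cycle viewpoint of Trotter and Moore [16]. Let $R$ have Ferrers dimension at most $d$. Form a digraph on the pairs $(a,a')\notin R$, with $(a,a')\to(e,e')$ when $aRe'$. It is a $d$-dominance digraph with at most $n^2$ vertices. Apply Theorem 2.

List one part as $(a_1,a'_1),\dots,(a_m,a'_m)$ in topological order, so that $a_iRa'_j$ implies $i<j$. Put
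$$f(a)=\max\{i:a_i=a\},\qquad g(a')=\min\{j:a'_j=a'\}-1,$$
with default values $0$ and $m$ respectively. Then $aRa'$ implies $f(a)\le g(a')$, whereas $f(a_i)>g(a'_i)$ for every $i$. One such coordinate for each part gives a Ferrers representation of $R$. This proves part 3.

For a poset, take $R$ to be $\le$. In each new coordinate, the function $\varphi(a)=\max_{e\le a}f(e)$ is order-preserving and satisfies $f\le\varphi\le g$. Sorting by these functions, with ties broken by a fixed linear extension, gives a realizer.

For a graph of boxicity at most $d$, take $R$ to be "adjacent or equal". It has Ferrers dimension at most $2d$, because boxes $[l,r]$ and $[l',r']$ meet exactly when $(l,-r)\le(r',-l')$. Since $R$ is reflexive and symmetric, the intervals $[f(a),g(a)]$ form a box representation. Converting boxes to unit cubes costs a factor $\lceil\log_2n\rceil$ [7].

For Corollary 3, number the vertices and orient each edge towards its larger end. This gives a $(2d+1)$-dominance digraph, and its transitive sets induce comparability graphs. Both problems are polynomial-time solvable on comparability graphs. Colour the parts with disjoint palettes, or take the heaviest independent set found in one part. ∎

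## 3. The algorithm

### Notation

Let $V$ be the vertex set, $N=|V|\ge2$, and $L=\lceil\log_2(2N)\rceil$. For the analysis, fix a representation. Replace its values in each coordinate by their ranks, breaking ties with $x$-values first. We may thus assume that, in each coordinate, the $2N$ values are distinct elements of $(\mathbb Z+\frac12)\cap(0,2^L)$.

An integer $k=k(d,\varepsilon)$ will be chosen at the end of this section. Put
$$H=(2L)^{d^2},\qquad b=\lceil H^{1/k}\rceil .$$
Exponents written $O(1)$ depend only on $d$, **not on $k$**.

We write $\wedge,\vee$ for coordinatewise minimum and maximum. Empty minima are $+\infty$ and empty maxima are $-\infty$. Let $\mathrm{Out}(S)$ and $\mathrm{In}(S)$ be the sets of *common* out-neighbours and in-neighbours of $S$. A *biclique* is a pair $(A,B)$ with $B\subseteq\mathrm{Out}(A)$. For $s\in[-\infty,\infty]^d$, define
$$X(s)=\{v:x(v)\le s\},\qquad \bar X(s)=\mathrm{In}(\mathrm{Out}(X(s))),$$
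$$Y(s)=\{v:s\le y(v)\},\qquad \bar Y(s)=\mathrm{Out}(\mathrm{In}(Y(s))).$$
Since $Y(s)\subseteq\mathrm{Out}(X(s))$, we have $\bar X(s)\subseteq\mathrm{In}(Y(s))$. Hence $(\bar X(s),\bar Y(s))$ is a biclique.

The *reversed instance* is obtained by reversing all arcs, exchanging $x$ with $y$, and reflecting each coordinate by $t\mapsto2^L-t$.

### Covering the arcs

**Lemma 4.** *In polynomial time one can cover all arcs by bicliques with nonempty sides and $\sum(|A|+|B|)\le K_0N$, where $K_0=L^{O(1)}$.*

*Proof.* Label an arc $p\to q$ by the $d$ smallest dyadic intervals containing the pairs $\{x_i(p),y_i(q)\}$. In each interval, $x_i(p)$ lies in the left half and $y_i(q)$ in the right half. The tails and heads of arcs with a given label therefore form a biclique. Each vertex is a tail for at most $L^d$ labels, and likewise a head. So a cover of cost at most $2NL^d$ exists.

Greedy weighted set cover loses a factor $O(\log N)$ [8]. To implement it, note that every biclique $(A,B)$ is contained in some $(\mathrm{In}(\mathrm{Out}(T)),\mathrm{Out}(T))$ with $|T|\le d$: choose $T\subseteq A$ attaining the coordinatewise maxima of $x$ on $A$. Within each of these polynomially many bicliques, the greedy choice is a densest-subgraph problem on the uncovered arcs. That problem is polynomial-time solvable [10]. ∎

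For each biclique $(A,B)$ of the cover, put $z=\bigvee_{p\in A}x(p)$. Thus
$$x(p)\le z\le y(q)\qquad(p\in A,\ q\in B).\tag{1}$$
Section 4 attaches to each such biclique a set $\mathcal G$ of $L^{O(1)}$ points, called its *grid*. The grid is unknown to the algorithm and does not depend on its random choices.

### Subdividing the bicliques

For each $(A,B)$, sample $m_0$ elements of $A$ independently and uniformly, where $m_0=L^{O(1)}$ is sufficiently large. Partition $A$ into *cells* according to membership in the sets $\mathrm{In}(\mathrm{Out}(T))$, where $T$ ranges over sets of at most $d$ samples. Partition $B$ symmetrically.

There are at most $(m_0+1)^d$ such sets, and each has the form $X(s)$. Each side therefore has at most $((m_0+1)^d+1)^d=L^{O(1)}$ cells.

A *tile* is a pair $(P,Q)$ consisting of a cell of $A$ and a cell of $B$. The tiles cover all arcs. A vertex is *light* if it lies in at most $4K_0$ bicliques of the cover. A light vertex lies in at most $K=L^{O(1)}$ tiles.

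A light vertex $v$ is *clean* if, for every biclique $(A,B)$ of the cover and every $s$ in its grid:

- if $v\in A\cap X(s)$, then the cell of $v$ in $A$ is contained in $\bar X(s)$;
- if $v\in B\cap Y(s)$, then the cell of $v$ in $B$ is contained in $\bar Y(s)$.

**Lemma 5.** *With probability at least $1/2$, at least $N/2$ vertices are clean.*

*Proof.* At most $N/4$ vertices are not light. Fix $A$ and $s$, and let $v\in A\cap X(s)$. Suppose that for each $i$ some sample in $A\cap X(s)$ has $x_i$-value at least $x_i(v)$. These samples form a set $T$ with $v\in\mathrm{In}(\mathrm{Out}(T))\subseteq\bar X(s)$, so the first condition holds.

Ranking $A\cap X(s)$ in each coordinate shows that the expected number of exceptions is at most
$$d\sum_{t=1}^{|A|}(1-t/|A|)^{m_0}\le d|A|/m_0.$$
The same argument applies to $B$. For a large enough $m_0=L^{O(1)}$, the sum over all sides and grid points is at most $N/8$. Apply Markov's inequality. ∎

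### The semidefinite program

For each vertex introduce a vector $w_v$ with $\|w_v\|\le1$ and a number $\kappa_v\in[0,1]$. Require $\kappa_v=0$ unless $v$ is light. For each tile $\tau$ introduce vectors $t_\tau,t'_\tau$ of norm at most $\Gamma$. Maximize $\sum_v\kappa_v$ subject to the following constraints.

- **(S1)** If $\tau=(P,Q)$, then $\langle w_p,t_\tau\rangle=0$ for $p\in P$, and $\langle w_q,t'_\tau\rangle=0$ for $q\in Q$.
- **(S2)** If $\tau=(P,Q)$ and $\sigma=(P',Q')$ are tiles, $q\in Q\cap P'$, and $(P,Q')$ is not a biclique, then $\langle w_q,t_\tau\rangle+\langle w_q,t'_\sigma\rangle\ge\kappa_q$.

Sections 4–6 prove the following.

**Proposition 6.** *For some $\Gamma=C(d,k)\,b^{O(1)}$, the program has a feasible solution in which $\kappa$ is the indicator of the clean vertices.*

### Rounding: proof of Theorem 2

With probability at least $1/2$, the optimum is at least $N/2$. In that case at least $N/3$ vertices have $\kappa_v\ge1/4$.

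Let $\gamma$ be a standard Gaussian vector, and put $\lambda^2=800\Gamma^2\ln(8K)$. Select $v$ if $\kappa_v\ge1/4$ and
$$|\langle\gamma-\lambda w_v,t\rangle|\le\lambda/20$$
for both vectors $t$ of every tile containing $v$.

The selected set is transitive. Suppose that $p\to q\to u$ are selected and $p\not\to u$. Take tiles $\tau,\sigma$ covering the two arcs. By (S1) and the selection conditions for $p$ and $q$, we have $\langle w_q,t_\tau\rangle\le1/10$. Likewise, using $u$, we have $\langle w_q,t'_\sigma\rangle\le1/10$. This contradicts (S2).

A vertex with $\kappa_v\ge1/4$ is selected exactly when $\gamma\in E+\lambda w_v$, where $E$ is an intersection of at most $2K$ symmetric slabs. The Gaussian tail bound gives $\Pr[\gamma\in E]\ge1/2$. By symmetry of $E$,
$$\Pr[\gamma\in E+\lambda w_v]
=e^{-\lambda^2\|w_v\|^2/2}\,\mathbb E\big[1_E(\gamma)\cosh\langle\gamma,\lambda w_v\rangle\big]
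\ge\tfrac12e^{-\lambda^2/2}.$$
These estimates have constant slack, so solving the program to a small additive error suffices.

We have $\lambda^2=O_{d,k}(L^{O(1)/k}\log L)$. Choose $k$ so that this is $O(L^\varepsilon)$. The selected set then contains an expected fraction at least $\theta=2^{-O(L^\varepsilon)}$ of the vertices. Remove it and repeat the whole procedure on the remaining induced subdigraph. After $\lceil\theta^{-1}\ln(2N)\rceil$ rounds, no vertex remains with probability at least $1/2$. ∎

## 4. Structure of the hidden representation

Nothing in the remaining sections has to be computed.

### 4.1 Scales

For $j\ge0$, a *$j$-block* is an open interval between consecutive multiples of $2^j$. Write $\lfloor t\rfloor_j$ and $\lceil t\rceil_j$ for the endpoints of the $j$-block containing $t$.

Let $\ell_i(v)\in\{0,\dots,L-1\}$ be the largest $j$ such that $x_i(v)$ and $y_i(v)$ lie in different $j$-blocks. They lie in a common $(\ell_i(v)+1)$-block, whose midpoint $c_i(v)$ separates them. The *signs* of $v$ are the signs of $y_i(v)-x_i(v)$. The *type* of $v$ consists of its signs and its levels $\ell_i(v)$. There are at most $(2L)^d$ types.

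Put $c^-(v)=c(v)\wedge y(v)$ and $c^+(v)=c(v)\vee x(v)$, and define
$$\xi(v)=\bigwedge\{y(u):u\in\mathrm{Out}(X(c^-(v))\cup\{v\})\},$$
$$\eta(v)=\bigvee\{x(u):u\in\mathrm{In}(Y(c^+(v))\cup\{v\})\}.$$
Then $x(v)\le\xi(v)$. Reversal exchanges $\xi$ and $\eta$.

**Lemma 7.**

(a) *If $p\to q\to u$, $x(p)\le\xi(q)$ and $\eta(q)\le y(u)$, then $p\to u$.*

(b) *If $p\to q$ and $p,q$ have the same type, then $\xi(p)\le\xi(q)$.*

*Proof.* (a) Every $o\in X(c^-(q))$ belongs to $\mathrm{In}(Y(c^+(q))\cup\{q\})$. Hence $x(o)\le\eta(q)\le y(u)$. Together with $q\to u$, this gives $\xi(q)\le y(u)$.

(b) It suffices to show $x(p)\vee c^-(p)\le c^-(q)$, since then $X(c^-(p))\cup\{p\}\subseteq X(c^-(q))$.

In a coordinate with $x_i<y_i$, the inequality $x_i(p)\le y_i(q)$ shows that the $(\ell_i+1)$-block of $p$ is not to the right of that of $q$. Thus $x_i(p)<c_i(p)\le c_i(q)=c_i^-(q)$. In a coordinate with $y_i<x_i$, we have $y_i(p)<x_i(p)\le y_i(q)=c_i^-(q)$. ∎

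### 4.2 Auxiliary partial orders

The *$b$-adic intervals* are the sets $\{tb^e,\dots,(t+1)b^e-1\}\subseteq\{0,\dots,b^k-1\}$. They form a tree of depth $k$. Such an interval is *near* an integer $a$ if its parent contains $a$. An integer is *near* $a$ if it is the minimum of an interval near $a$. At most $kb$ intervals, and at most $kb$ integers, are near any given $a$.

A *rule* $\pi$ specifies, for each coordinate $i$, a level $j_i\in\{0,\dots,L-1\}$ and one of the expressions
$$\lfloor x_i(v)\rfloor_{j_i},\qquad\lceil x_i(v)\rceil_{j_i},\qquad\lfloor y_i(v)\rfloor_{j_i}.$$
These expressions define a point $\pi(v)$. Let $V_\pi$ consist of the vertices $v$ such that $j_i$ is near $\ell_i(v)$ for every $i$. Put
$$\mathrm{Lo}_\pi(s)=\{v\in V_\pi\cap\bar X(s):\pi(v)\le s\},\qquad
\mathrm{Hi}_\pi(s)=\{v\in V_\pi\cap\bar Y(s):s\le\pi(v)\}.$$
We suppress $\pi$ when it is fixed. Write $p\prec q$ if $p\in\mathrm{Lo}(s)$ and $q\in\mathrm{Hi}(s)$ for some $s$. This implies $p\to q$. Moreover,
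$$q\in\mathrm{Hi}(s),\ q\prec u\quad\Longrightarrow\quad u\in\mathrm{Hi}(s).\tag{2}$$
Indeed, a witness $s'$ for $q\prec u$ satisfies $s\le\pi(q)\le s'$, so $\mathrm{Hi}(s')\subseteq\mathrm{Hi}(s)$. Thus $\prec$ is a strict partial order on $V_\pi$.

Let $h_i(v)$ be the maximum number of steps in a $\prec$-chain ending at $v$ along which $\xi_i$ strictly decreases. By Lemma 7(b), the vertices of such a chain have distinct types. Hence $0\le h_i<(2L)^d$. By definition,
$$p\prec q,\ h_i(q)\le h_i(p)\quad\Longrightarrow\quad\xi_i(p)\le\xi_i(q).\tag{3}$$
Write $h=(h_1,\dots,h_d)$. This vector takes at most $H$ values.

### 4.3 The grid

Consider a biclique of the cover, with its point $z$. Let $S(z)$ consist of the points $s$ such that each $s_i$ is $z_i$, $\lfloor z_i\rfloor_j$ or $\lceil z_i\rceil_j$ for some $0\le j<L$. For each rule $\pi$ and each $s\in S(z)$, define the nonincreasing functions
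$$\mu_i(t)=\min\{\xi_i(u):u\in\mathrm{Hi}_\pi(s),\ h_i(u)\le t\}\tag{4}$$
on the integers $0\le t<(2L)^d$.

The grid $\mathcal G$ consists of:

- the points of $S(z)$;
- all points $(\mu_1(t_1),\dots,\mu_d(t_d))$, over all $\pi$ and $s$;
- the reflections of the points that this construction gives for the reversed instance and the reflected $z$.

It has $L^{O(1)}$ points, as promised.

### 4.4 Relations with no long paths

The next definition describes a configuration that will arise from a Ramsey argument in Section 6.

A *pattern* is a tuple $\rho=(\pi,I^+,I^-,W^+,W^-)$. Here $\pi$ is a rule, $I^\pm\subseteq\{1,\dots,d\}$, and $W^\pm=\prod_iW_i^\pm$ are products of $b$-adic intervals. Let $V_\rho$ consist of those $v\in V_\pi$ for which both $W_i^+$ and $W_i^-$ are near $h_i(v)$, for every $i$.

A pair $p\prec q$ in $V_\rho$ is a *$\rho$-link* if there exist a point $M$ and vertices $q^+,q^-$ with $p\prec q^\pm$ and $h(q^\pm)\in W^\pm$, such that the following hold for both choices of sign.

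- **(L1)** $\xi_i(q)<M_i$ for some $i\in I^+\cup I^-$.
- **(L2)** $\xi_i(q^\pm)\le\xi_i(p)$ for $i\in I^\pm$, and $\xi_i(q)\le\xi_i(q^\pm)$ for $i\in I^\mp$.
- **(L3)** If $q\prec u$, $h(u)\in W^\pm$ and $M\not\le\xi(u)$, then $\xi_i(u)<M_i$ for some $i\in I^\mp$.
- **(L4)** If $q\preceq u$ and $h(u)=h(p)$, then $M\le\xi(u)$.

**Lemma 8.** *Every path of $\rho$-links has fewer than $H$ steps.*

*Proof.* Let $v_0,v_1,\dots$ be such a path, and let $M$ be the point belonging to its first link. We claim that every $v_t$ with $t\ge1$ has $\xi_i(v_t)<M_i$ for some $i\in I^+\cup I^-$. For $t=1$ this is (L1).

Suppose the claim holds for $v_t$. By symmetry, assume $i\in I^+$. Let $u$ be the vertex $q^+$ belonging to the link $(v_t,v_{t+1})$. By (L2), $\xi_i(u)\le\xi_i(v_t)<M_i$. Also $v_1\prec u$ and $h(u)\in W^+$. Condition (L3) for the first link gives $i'\in I^-$ with $\xi_{i'}(u)<M_{i'}$. By (L2) for $(v_t,v_{t+1})$,
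$$\xi_{i'}(v_{t+1})\le\xi_{i'}(u)<M_{i'}.$$
This proves the claim.

Now (L4) gives $h(v_t)\ne h(v_0)$ for all $t\ge1$. Applying this to every suffix of the path shows that all its $h$-vectors are distinct. ∎

For $v\in V_\rho$, let $g_\rho(v)<H$ be the maximum number of steps in a path of $\rho$-links ending at $v$. Every $\rho$-link $(p,q)$ satisfies $g_\rho(p)<g_\rho(q)$.

## 5. Tests and short vectors

A *height* is one of the functions $\ell_i$ on $V$, $h_i$ on some $V_\pi$, or $g_\rho$ on some $V_\rho$. All heights take values in $\{0,\dots,b^k-1\}$. The *basic sets* are:

1. $\{v:x_i(v)<y_i(v)\}$;
2. $\{v:j\text{ is near }\ell_i(v),\ x_i(v)\in Z\}$ for a $j$-block $Z$, and the same sets with $y_i$ in place of $x_i$;
3. $\phi^{-1}(J)$, for a height $\phi$ and a $b$-adic interval $J$.

The nearness conditions ensure that a vertex belongs to $V_\pi$ or $V_\rho$ for only $(kb)^{O(1)}$ rules and patterns. Hence **each vertex lies in only $(kb)^{O(1)}$ basic sets**.

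A *simple set* is a disjoint union of at most $kb$ basic sets, or the complement in $V$ of such a union. In particular, the subsets $\{\phi<t\}$ and $\{\phi\ge t\}$ of the domain of a height are simple. A *test of order $r$* is an intersection of at most $r$ simple sets.

Call $q\in Q$ *bad* for the tile $(P,Q)$ if $q$ is clean and $x(p)\not\le\xi(q)$ for some $p\in P$. The following is the key statement.

**Proposition 9.** *There are $r=r(d)$ and $\delta=\delta(d,k)>0$ with the following property. For every tile $(P,Q)$ and every probability distribution $\nu$ on its bad vertices, some test of order $r$ has $\nu$-measure at least $\delta$ and contains no clean vertex of $P$.*

*Proof of Proposition 6, assuming Proposition 9.* Let $e_v$ be the incidence vector of $v$ in the basic sets, with an extra coordinate equal to $1$. Then $\|e_v\|\le(kb)^{O(1)}$. The indicator of a simple set has the form $v\mapsto\langle e_v,t\rangle$ with $\|t\|^2\le kb+1$. Taking tensor products, the indicator of a test of order $r$ has the form $v\mapsto\langle e_v^{\otimes r},t\rangle$ with $\|t\|^2\le(kb+1)^r$.

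Fix a tile $\tau=(P,Q)$. If it has no bad vertex, put $t_\tau=0$. Otherwise, Proposition 9 and the minimax theorem give a distribution on tests that avoid the clean vertices of $P$, under which each bad vertex is covered with probability at least $\delta$. Let $t_\tau$ be the mean of their vectors, divided by $\delta$. Then $\langle e_v^{\otimes r},t_\tau\rangle$ is nonnegative for all $v$, is zero for clean $v\in P$, and is at least $1$ for bad $v$.

Construct the vectors $t'_\tau$ in the same way from the reversed instance, in an orthogonal space. For clean $v$, let $w_v$ be the direct sum of its two tensor vectors. For other $v$, put $w_v=0$. Then (S1) holds.

Consider an instance of (S2) with $q$ clean. Choose $p\in P$ and $u\in Q'$ with $p\not\to u$. By Lemma 7(a), either $q$ is bad for $\tau$, or it is bad for $\sigma$ in the reversed instance. So one of the two nonnegative terms in (S2) is at least $1$.

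Finally, scale all $w_v$ down by a common factor to have norm at most $1$, and scale the tile vectors up by the same factor. Since $r$ depends only on $d$, their norms are at most $\delta^{-1}(kb)^{O(1)}$. ∎

## 6. Proof of Proposition 9

### 6.1 A Ramsey lemma

Two vertices *agree* on a set if both belong to it or neither does.

**Lemma 10.** *For all positive integers $m,c,t$ there is $\delta_0>0$ with the following property. Let $\nu$ be a distribution on $V$. Colour the ordered pairs from its support, including equal pairs, with $c$ colours. Assign at most $t$ simple sets to each sequence of $m-1$ vertices from the support.*

*Then there are $q^1,\dots,q^m$ in the support such that:*

- *all pairs $(q^\alpha,q^\beta)$ with $\alpha<\beta$ have the same colour;*
- *$\nu(T_\alpha)\ge\delta_0$ for every $\alpha$, where $T_\alpha$ is the test consisting of the vertices that agree with $q^\alpha$ on all sets assigned to the sequence with its $\alpha$th term deleted.*

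*Proof.* Sample the terms independently from $\nu$. Let $R$ be the $c$-colour Ramsey number for cliques of size $m$. Any $R$ samples contain a monochromatic subsequence of length $m$. So the first property holds with probability at least $\binom Rm^{-1}$.

Condition on all terms except $q^\alpha$. The assigned sets partition $V$ into at most $2^t$ parts. The probability that $q^\alpha$ lands in a part of measure less than $\delta_0$ is at most $2^t\delta_0$. Choose $\delta_0$ with $m2^t\delta_0<\binom Rm^{-1}$. ∎

We record a consequence for heights. For $a\ne a'$, let $J(a,a')$ be the largest $b$-adic interval containing $a$ but not $a'$. Put $J(a,a)=\{a\}$.

An application of Lemma 10 with $m\ge3$ *tracks* a height $\phi$ if, writing $J=J(\phi(q),\phi(q'))$:

- the colour of $(q,q')$ records $|J|$ and the sign of $\phi(q')-\phi(q)$;
- the sets assigned to a sequence include $\{\phi<\min J\}$ and $\{\phi\le\max J\}$ for every ordered pair $(q,q')$ of its terms.

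In that case $J^\alpha=J(\phi(q^\alpha),\phi(q^\beta))$ does not depend on $\beta\ne\alpha$. Either $\phi$ is constant along the sequence and all $J^\alpha$ are the same singleton, or $\phi$ is strictly monotone and the $J^\alpha$ are distinct siblings in the tree. The assigned sets give the following property.

> **(P)** Let $v\in T_\alpha$ lie in the domain of $\phi$. For each $\beta\ne\alpha$, the value $\phi(v)$ is below, inside or above $J^\beta$ exactly as $\phi(q^\alpha)$ is. If $1<\alpha<m$, then every $J^\beta$ is near $\phi(v)$.

Now fix a tile $(P,Q)$, the point $z$ of its biclique, and a distribution $\nu$ on its bad vertices. Suppose, for a contradiction, that
$$\text{every test of order $r$ and measure at least $\delta$ contains a clean vertex of }P.\tag{5}$$
We apply Lemma 10 twice. In both applications, $m$ and $t$ depend only on $d$, while $c$ depends only on $d$ and $k$. Take $r$ to be the sum of the two values of $t$, and $\delta$ the product of the two values of $\delta_0$.

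### 6.2 Finding a part of the tile inside one auxiliary order

**Claim.** *There are a rule $\pi$, a point $s\in S(z)$, and a test $T\subseteq V_\pi$, with the order and measure supplied by the first application of Lemma 10, such that*
$$P\cap T\subseteq\mathrm{Lo}_\pi(s),\qquad Q\cap T\subseteq\mathrm{Hi}_\pi(s).\tag{6}$$

*Proof.* Apply Lemma 10 with $m=7$, tracking every $\ell_i$, with the following additions.

For an ordered pair $(q,q')$ and a coordinate $i$, let $j=\min J(\ell_i(q),\ell_i(q'))$, and let $Z_i(q,q')$ be the $j$-block containing $z_i$. The colour of $(q,q')$ also records the signs of both vertices, whether $x_i(q')\in Z_i(q,q')$, and whether $y_i(q)\in Z_i(q',q)$. The sets assigned to a sequence also include all basic sets of kind 1, and those of kind 2 for the blocks $Z_i(q,q')$ determined by its pairs.

Put $T=T_4$. By (5), choose a clean vertex $p^*\in P\cap T_6$. We shall choose $\pi$ and $s$ so that
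$$x(p^*)\le s\le y(q^2),\qquad
\pi(p)\le s\le\pi(q)\quad(p\in P\cap T,\ q\in Q\cap T).\tag{7}$$
Since $p^*$ and $q^2$ are clean, the first inequalities give $P\subseteq\bar X(s)$ and $Q\subseteq\bar Y(s)$. Thus (7) and $T\subseteq V_\pi$ imply (6).

We treat each coordinate separately and omit its subscript. Put $j^\alpha=\min J^\alpha$, and let $Z^\alpha$ be the $j^\alpha$-block containing $z$. By (P), every $j^\alpha$ is near $\ell(v)$ for all $v\in T\cup\{p^*\}$. Our rule will use one of these levels, so $T\subseteq V_\pi$. Also, for a block $Z^\beta$ with $\beta\notin\{4,6\}$, whether $x$ or $y$ lies in it transfers from $q^4$ to every vertex of $T$, and from $q^6$ to $p^*$.

Since the sequence is monochromatic, one of six cases occurs. We use (1) in each.

1. **$\ell$ increases, and $x(q^\beta)\notin Z^\alpha$ for $\alpha<\beta$.** Take $j=j^5$, $s=\lfloor z\rfloor_j$ and $\pi(v)=\lfloor x(v)\rfloor_j$. Since $x(p^*)\notin Z^5$, we have $x(p^*)<s<z\le y(q^2)$. For $v\in T$ we have $\ell(v)<j$, so $\pi(v)=\lfloor y(v)\rfloor_j$ as well. The remaining inequalities follow from (1).

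2. **$\ell$ increases, and $x(q^\beta)\in Z^\alpha$ for $\alpha<\beta$.** Take $j=j^1$, $s=\lceil z\rceil_j$ and $\pi(v)=\lceil x(v)\rceil_j$. Then $\pi=s$ on $T$. Since $x(q^2)\in Z^1$ and $\ell(q^2)\ge j$, we have $y(q^2)\notin Z^1$. Hence $x(p^*)\le z<s<y(q^2)$.

3. **$\ell$ decreases, and $y(q^\alpha)\notin Z^\beta$ for $\alpha<\beta$.** Take $j=j^3$, $s=\lceil z\rceil_j$ and $\pi(v)=\lceil x(v)\rceil_j$. Since $y(q^2)\notin Z^3$, we have $x(p^*)\le z<s<y(q^2)$. For $v\in T$ we have $\ell(v)<j$, so $\pi(v)=\lceil y(v)\rceil_j$ as well. Again use (1).

4. **$\ell$ decreases, and $y(q^\alpha)\in Z^\beta$ for $\alpha<\beta$.** Take $j=j^7$, $s=\lfloor z\rfloor_j$ and $\pi(v)=\lfloor y(v)\rfloor_j$. Then $\pi=s$ on $T$. Since $y(p^*)\in Z^7$ and $\ell(p^*)\ge j$, we have $x(p^*)\notin Z^7$. Hence $x(p^*)<s<z\le y(q^2)$.

In the last two cases, all vertices of $T\cup\{p^*,q^2\}$ have the same level $j$ and the same sign.

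5. **$\ell$ is constant and $x<y$.** Let $s$ be the midpoint of the $(j+1)$-block containing $z$, which is $\lfloor z\rfloor_j$ or $\lceil z\rceil_j$. Take $\pi(v)=\lceil x(v)\rceil_j=c(v)$. Comparing $(j+1)$-blocks gives $x(p)<c(p)\le s\le c(q)<y(q)$ for all the relevant $p\in P$ and $q\in Q$.

6. **$\ell$ is constant and $y<x$.** Take $s=z$ and $\pi(v)=\lfloor x(v)\rfloor_j=c(v)$. Then $c(p)<x(p)\le s\le y(q)<c(q)$ for all the relevant $p$ and $q$.

This proves (7) and the claim. ∎

### 6.3 Finding two links that give a contradiction

Fix $\pi,s,T$ from the claim, and the corresponding functions $\mu_i$ from (4). Put
$$M=\bigvee_{p\in P}x(p).$$
Every bad vertex $q$ satisfies $M\not\le\xi(q)$.

Let $p\in P\cap T$ be clean. By (3) and (6), $x_i(p)\le\xi_i(p)\le\mu_i(h_i(p))$. Define $a_i(p)$ to be the least value of the function $\mu_i$ that is at least $x_i(p)$. Then $a(p)$ is a grid point and $a_i(p)\le\mu_i(h_i(p))$. Consequently,
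$$u\in\mathrm{Hi}(s),\ h_i(u)\le h_i(p)\quad\Longrightarrow\quad a_i(p)\le\xi_i(u).\tag{8}$$
We also have
$$a(p)\le\xi(u)\quad\Longrightarrow\quad M\le\xi(u).\tag{9}$$
Indeed, under the hypothesis of (9), every vertex $o$ in the set defining $\xi(u)$ has $y(o)\ge a(p)$, and so belongs to $\mathrm{Out}(X(a(p)))$. Since $p$ is clean, $P\subseteq\bar X(a(p))$. Hence $M\le y(o)$.

**A second sequence.** Apply Lemma 10 to $\nu$ conditioned on $T$, tracking every $h_i$. Let $m$ be two more than the $4^d$-colour Ramsey number for cliques of size 14.

Put $W(q,q')=\prod_iJ(h_i(q),h_i(q'))$. Assign to a sequence, in addition, all the sets
$$\{v\in V_\rho:g_\rho(v)\ge g_\rho(q'')\},\qquad
\rho=(\pi,I^+,I^-,W(q,q'),W(q',q)),\tag{10}$$
where $q,q',q''$ are among its terms, $I^\pm$ are arbitrary, and $q''\in V_\rho$. There are at most $4^dm^3$ such sets.

For each term $q^\alpha$ of the resulting sequence, (5) gives a clean vertex $p^\alpha\in P\cap T\cap T_\alpha$. Discard the first and last indices. By Ramsey's theorem, keep 14 indices, renumbered $1,\dots,14$, on which the sets
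$$I^+=\{i:\xi_i(q^\beta)<a_i(p^\alpha)\},\qquad
I^-=\{i:\xi_i(q^\alpha)<a_i(p^\beta)\}\qquad(\alpha<\beta)$$
do not depend on $\alpha,\beta$. Since $q^2$ is bad, (9) shows that $I^+\ne\emptyset$.

**Interleaving.** Let $i\in I^+$. By (8) and (P), $h_i$ strictly increases along the sequence. We have
$$\mu_i(h_i(q^{\alpha+1}))\le\xi_i(q^{\alpha+1})<a_i(p^\alpha).$$
By minimality of $a_i(p^\alpha)$, the left side is less than $x_i(p^\alpha)$. By (P), $h_i(p^{\alpha+2})>h_i(q^{\alpha+1})$. Therefore
$$a_i(p^{\alpha+2})\le\mu_i(h_i(p^{\alpha+2}))\le\mu_i(h_i(q^{\alpha+1}))<x_i(p^\alpha).\tag{11}$$
Also $a_i(p^{\alpha+2})\le\xi_i(q^\alpha)$ by (8). For $\beta\ge\alpha+3$, the definition of $I^+$ gives $\xi_i(q^\beta)<a_i(p^{\alpha+2})$. Hence
$$\xi_i(q^\beta)<\min\{x_i(p^\alpha),\xi_i(q^\alpha)\}\qquad(\beta\ge\alpha+3).\tag{12}$$
For $i\in I^-$, both (11) and (12) hold with the order of the indices reversed.

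**The links.** Set
$$q^+=q^{11},\quad q^-=q^4,\quad W^+=W(q^{11},q^4),\quad W^-=W(q^4,q^{11}),$$
and let $\rho=(\pi,I^+,I^-,W^+,W^-)$. We verify that $(p,q)$ is a $\rho$-link whenever $p\in\{p^7,p^8\}$ and $q\in\{q^7,q^8\}$.

Both vertices lie in $V_\rho$ by (P). By (6), $p\prec q$ and $p\prec q^\pm$. Clearly $h(q^\pm)\in W^\pm$.

*(L1).* For $i\in I^+$, (12) gives $\xi_i(q)<x_i(p^1)\le M_i$.

*(L2).* For $i\in I^+$, (12) gives $\xi_i(q^{11})<x_i(p)\le\xi_i(p)$ and $\xi_i(q)<\xi_i(q^4)$. For $i\in I^-$, its reversed form gives $\xi_i(q^4)<\xi_i(p)$ and $\xi_i(q)<\xi_i(q^{11})$.

*(L3).* Suppose $q\prec u$, $h(u)\in W^+$ and $M\not\le\xi(u)$. By (2), $u\in\mathrm{Hi}(s)$. By (9), some coordinate $i$ has
$$\xi_i(u)<a_i(p^{12}).$$
By (8), $h_i(u)>h_i(p^{12})$. Since $h_i(u)\in W_i^+$, property (P) forces $h_i$ to decrease along the sequence. Thus $h_i(u)<h_i(q)$, and (3) gives
$$\xi_i(q)\le\xi_i(u)<a_i(p^{12}).$$
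This says that $i\in I^-$. The reversed form of (11) now gives
$$\xi_i(u)<a_i(p^{12})<x_i(p^{14})\le M_i,$$
as required. For $W^-$, reverse the indices and use $p^3,p^1$ in place of $p^{12},p^{14}$.

*(L4).* If $q\preceq u$ and $h(u)=h(p)$, then (2) and (8) give $a(p)\le\xi(u)$. Apply (9).

**The contradiction.** Write $\{\alpha,\beta\}=\{7,8\}$ with $g_\rho(q^\alpha)\ge g_\rho(q^\beta)$. The set
$$\{v\in V_\rho:g_\rho(v)\ge g_\rho(q^\beta)\}$$
is one of the sets (10), and is determined by terms with indices other than $\alpha$. It contains $q^\alpha$, so it contains $p^\alpha$. Thus $g_\rho(p^\alpha)\ge g_\rho(q^\beta)$. But $(p^\alpha,q^\beta)$ is a $\rho$-link, so $g_\rho(p^\alpha)<g_\rho(q^\beta)$.

This contradiction proves Proposition 9, and with it Proposition 6 and Theorems 1 and 2. ∎

## 7. Remaining questions

The exponent of the running time depends on $d$, and the constants supplied by Ramsey's theorem are very large. By [6], an $n^{o(1)}$ approximation ratio in polynomial time is impossible for unrestricted dimension unless NP = ZPP. The present argument does not decide whether polylogarithmic dimension can be achieved for each fixed $d$.
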